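\documentclass[a4paper,11pt]{amsart}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[british]{babel}

\title{One-relator groups with the same finite quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[lem]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[lem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ov}[1]{\overline{#1}}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Hom{Hom}

\begin{document}

\begin{abstract}
An old question asks whether two residually finite one-relator groups with the same finite quotients must be isomorphic. We answer it in the negative, by constructing infinitely many residually finite one-relator groups that have the same profinite completion and are pairwise non-commensurable. We also give arbitrarily large finite families on two generators, and show that having a one-relator presentation is not a profinite property of finitely presented residually finite groups.
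\end{abstract}

\maketitle

\section{Introduction}

Let $n \geq 2$, and let $m \geq 1$ be a divisor of some power of $n$. Writing $c$ for the commutator $[x,y] = xyx^{-1}y^{-1}$, we define one-relator groups
\begin{align}
G_3(n,m) &= \langle x,y,s \mid (s^{-1}c^ms^2)\, c\, (s^{-1}c^ms^2)^{-1} = c^n \rangle, \label{eq:G3} \\
G_4(n,m) &= \langle x,y,s,u \mid (u^2sc^ms^{-1})\, c\, (u^2sc^ms^{-1})^{-1} = c^n \rangle. \label{eq:G4}
\end{align}
Given $k \geq 2$ and an integer $q$ coprime to $1+n+\cdots+n^{k-1}$, we also set
\begin{equation} \label{eq:G2}
G_2(n,k,q) = \langle a,t,x \mid tat^{-1} = a^n,\ x^2 = a^qt^k \rangle.
\end{equation}
For suitable $q$, this is a one-relator group on two generators. The restrictions on $n$, $m$, $k$ and $q$ are in force throughout, and they apply to $\ov m$ and $\ov q$ as well.

Two finitely generated groups have the same finite quotients precisely when their profinite completions are isomorphic \cite{dfpr}. A general one-relator group is not determined by its finite quotients: G.~Baumslag found a non-cyclic one whose finite quotients are all cyclic \cite{baumslag69}. The question of whether two \emph{residually finite} one-relator groups with the same finite quotients must be isomorphic goes back to Baumslag's problems on one-relator groups \cite{baumslag74}, and as far as we know it has remained open. A positive answer would solve the isomorphism problem for these groups. D.~Moldavanski and N.~Sibiryakova gave a positive answer when one of the groups is a soluble Baumslag--Solitar group \cite{ms}, and J.~Wykowski showed that the latter groups are determined by their finite quotients among all finitely generated residually finite groups \cite{wykowski}.

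The closest negative result known to us is due to C.-F.~Nyberg-Brodda \cite{nb}, who recently constructed arbitrarily large finite families of non-isomorphic free-by-cyclic groups with a common profinite completion. Infinite families exist among finitely presented metabelian groups, by work of P.~F.~Pickel \cite{pickel}. The following result shows that they exist among residually finite one-relator groups too. Here two groups are \emph{commensurable} if they have isomorphic subgroups of finite index, and $n^\Z = \{ n^j \mid j \in \Z \}$.

\begin{thm} \label{thm:main}
The groups $G_3(n,m)$, $G_4(n,m)$ and $G_2(n,k,q)$ are residually finite, and up to isomorphism their profinite completions do not depend on $m$ or $q$. Moreover, the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \label{it:main-3} We have $G_3(n,m) \cong G_3(n,\ov m)$ if and only if $\ov m/m \in n^\Z$.
\item \label{it:main-4} If $G_4(n,m)$ and $G_4(n,\ov m)$ are commensurable, then $\ov m/m \in n^\Z$ or $\ov m m \in n^\Z$.
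\item \label{it:main-2} Let $k$ be an odd prime. Then $G_2(2,k,q)$ and $G_2(2,k,\ov q)$ are isomorphic if and only if they are commensurable, if and only if $\ov q \equiv \pm 2^i q \pmod{2^k-1}$ for some $i \geq 0$. If $(2^l-1)q \equiv 1 \pmod{2^k-1}$ for some $l \in \{1,\ldots,k-1\}$, then $G_2(2,k,q)$ is a two-generator one-relator group.
\end{enumerate}
\end{thm}

To distinguish these groups, we follow the method used by M.~Valiunas to classify Leary--Minasyan groups \cite{valiunas}. There one recovers a vertex group and its edge groups from the abstract group, so that an isomorphism becomes a linear map subject to arithmetic constraints. In \cite[Lemma~5.5 and Example~5.7]{valiunas}, the Galois automorphism $\zeta \mapsto \zeta^q$ shows that a matrix $C$ of finite order and a power $C^q$ are conjugate over $\Q$, although an ideal class separates them over $\Z$.

Our groups all contain the Baumslag--Solitar group $\Z[1/n] \rtimes \Z$, and the linear maps in question are multiplications by units of $\Z[1/n]$. In parts \ref{it:main-3} and \ref{it:main-4}, the resulting invariant comes from the class of $m$ in $\Z[1/n]^\times / {\pm n^\Z}$, a group that is infinite unless $n$ is a prime power. The element $c$ has order coprime to $m$ in every finite quotient, and a Galois automorphism then hides $m$ from finite groups: see Proposition~\ref{prop:profinite}. The idea of replacing the boundary of a surface by a power without changing the profinite completion also appears in G.~Wilkes' work on graph manifolds \cite{wilkes}, where it produces finite families.

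Taking $n = 6$ and letting $m$ run over the powers of $2$, we obtain the following.

\begin{cor} \label{cor:infinite}
For each $d \geq 3$, there are infinitely many pairwise non-isomorphic residually finite $d$-generator one-relator groups with isomorphic profinite completions. For $d = 4$, they may be chosen to be pairwise non-commensurable.
\end{cor}

Part~\ref{it:main-2} shows that the answer is negative already for two generators.

\begin{cor} \label{cor:two}
There are arbitrarily large finite families of pairwise non-commensurable residually finite two-generator one-relator groups with isomorphic profinite completions. One such pair is
\[
\langle x,y \mid yx^2y^{-1} = x^2y^{-5}x^2 \rangle \qquad \text{and} \qquad \langle x,y \mid x^2yx^{-2} = y^3x^{-2}y^2x^{-2}y \rangle.
\]
\end{cor}

Finally, Theorem~\ref{thm:main} and an ideal class computation (Example~\ref{ex:not-or}) show that finite quotients do not detect the class of one-relator groups.

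\begin{cor} \label{cor:not-or}
There are two finitely presented residually finite groups with isomorphic profinite completions, exactly one of which is a one-relator group.
\end{cor}

\begin{rmk}
We do not know whether Corollary~\ref{cor:infinite} holds for $d = 2$. Our groups are torsion-free and not hyperbolic, so the results say nothing about hyperbolic one-relator groups, and in particular nothing about those with torsion.
\end{rmk}

Section~\ref{sec:prelim} contains the facts we need on Baumslag--Solitar groups, and studies the trees and finite quotients that arise when surfaces are attached to a group. Sections \ref{sec:three}, \ref{sec:four} and \ref{sec:two} deal with the groups \eqref{eq:G3}, \eqref{eq:G4} and \eqref{eq:G2}, in this order. Theorem~\ref{thm:main} and its corollaries are deduced in Section~\ref{sec:proof}.

\section{Preliminaries and the main construction} \label{sec:prelim}

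\subsection{Soluble Baumslag--Solitar groups}

We write $R = \Z[1/n]$ and
\[
B = \langle a,t \mid tat^{-1} = a^n \rangle = R \rtimes \langle t \rangle,
\]
and denote by $a^r$ the element of $B$ corresponding to $r \in R$. The group $B$ acts faithfully on $\Q$, with $a^rt^j$ acting as the affine map $z \mapsto n^jz+r$. In particular, $B$ is linear and so residually finite. An element of $B$ that is not a translation has exactly one fixed point in $\Q$.

Part~\ref{it:B-affine} below is a variant of \cite[Proposition~4.2]{valiunas} in rank one.

\begin{lem} \label{lem:B}
The following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \label{it:B-aut} For $\mu \in R^\times$ and $r \in R$, there is an automorphism of $B$ with $a \mapsto a^\mu$ and $t \mapsto a^rt$. It sends $a^qt^k$ to $a^{\mu q+rN}t^k$, where $N = 1+n+\cdots+n^{k-1}$.
\item \label{it:B-index} If a subgroup of $R$ has finite index $j$, then it equals $jR$ and $\gcd(j,n) = 1$.
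\item \label{it:B-affine} Every isomorphism $\Phi\colon P \to \ov P$ between finite index subgroups of $B$ is conjugation by an invertible affine map of $\Q$.
\end{enumerate}
\end{lem}

\begin{proof}
Part~\ref{it:B-aut} is immediate from the semidirect product decomposition. In \ref{it:B-index}, multiplication by $n$ is surjective on the quotient, so $\gcd(j,n) = 1$. The subgroup contains $jR$, which then also has index $j$.

For \ref{it:B-affine}, note that $g \in P$ is a translation if and only if it is conjugate in $P$ to $g^j$ for some $j \geq 2$. Hence $\Phi$ maps $P \cap R$ onto $\ov P \cap R$, necessarily by multiplication by some $\mu \in \Q^\times$. Conjugation by an affine map multiplies translations by its slope, so $\Phi$ preserves slopes. Now $P$ is generated by $P \cap R$ and one element $h \notin R$. The affine map of slope $\mu$ that takes the fixed point of $h$ to the fixed point of $\Phi(h)$ has the required property.
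\end{proof}

\subsection{Attaching surfaces and actions on trees}

All actions on trees will be simplicial and without inversions. We refer to \cite{serre} for Bass--Serre theory, and write $G_v$ for the stabiliser of a vertex or edge $v$. An action is \emph{$2$-acylindrical} if no non-trivial element fixes a geodesic of length $3$ pointwise.

\begin{lem} \label{lem:elliptic}
If a finite index subgroup $P \leq B$ acts $2$-acylindrically on a tree, then it fixes a vertex.
\end{lem}

\begin{proof}
A non-trivial element $g \in P \cap R$ is conjugate in $P$ to a proper power of itself, so its translation length is zero. Its fixed set is therefore a non-empty subtree of diameter at most $2$. Any two such elements have a common non-trivial power, so the union of these subtrees is a directed union, and is again a subtree of diameter at most $2$. This subtree is $P$-invariant. Thus $P$ fixes its centre, and hence a vertex.
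\end{proof}

By a \emph{surface} we mean a compact connected surface $\Sigma$, possibly non-orientable, with non-empty boundary and $\chi(\Sigma) < 0$. Then $\pi_1(\Sigma)$ is a non-abelian free group. Its \emph{boundary subgroups} are the conjugates of the fundamental groups of the boundary components, and any two distinct boundary subgroups intersect trivially.

Let $\gamma_1,\ldots,\gamma_r \in \pi_1(\Sigma)$ represent the boundary components, and let $h_1,\ldots,h_r$ be elements of infinite order in a group $P$. Consider the graph of groups with vertex groups $P$ and $\pi_1(\Sigma)$ and with $r$ edges, the $i$-th of which identifies $\gamma_i$ with $h_i$. We say that its fundamental group is obtained by \emph{attaching $\Sigma$ to $P$ along $h_1,\ldots,h_r$}. Several surfaces may be attached to $P$ in the same way.

A \emph{surface tree} for a group $G$ is a $G$-tree with an invariant partition of its vertices into \emph{base vertices} and \emph{surface vertices}, such that
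\begin{itemize}
\item every edge joins a base vertex to a surface vertex; and
\item for each surface vertex $w$, the group $G_w$ is the fundamental group of a surface, and $e \mapsto G_e$ is a bijection from the edges at $w$ to the boundary subgroups of $G_w$.
\end{itemize}
The Bass--Serre tree of a group obtained by attaching surfaces is a surface tree. A surface tree is $2$-acylindrical, since any geodesic of length $3$ has a surface vertex in its interior. By passing to finite covers of the surfaces, we see that a surface tree for $G$ is also one for every finite index subgroup of $G$.

We use the following standard consequence of the duality between splittings of surface groups and simple closed curves.

\begin{prop}[see {\cite[Proposition~5.4]{gl}}] \label{prop:curves}
Let $\Sigma$ be a surface, and let $\pi_1(\Sigma)$ act on a tree with cyclic (possibly trivial) edge stabilisers. Suppose that each boundary subgroup fixes a vertex, but $\pi_1(\Sigma)$ does not. Then some edge is fixed by an element that lies in no boundary subgroup.
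\end{prop}

The next lemma is an instance of the uniqueness of JSJ decompositions \cite{gl}, for which we give a direct proof.

\begin{lem} \label{lem:rigid}
Let $T$ and $\ov T$ be surface trees for $G$. Suppose that the stabiliser of any base vertex of either tree is not free, and fixes a vertex of the other tree. Then there is a $G$-equivariant isomorphism $T \to \ov T$ taking base vertices to base vertices.
\end{lem}

\begin{proof}
Edge stabilisers are cyclic, so a non-cyclic subgroup of $G$ fixes at most one vertex of each tree. Let $v$ be a base vertex of $T$. Then $G_v$ fixes a vertex $\ov v$ of $\ov T$, which is a base vertex as $G_v$ is not free. In turn $G_{\ov v}$ fixes a vertex of $T$, and this must be $v$ because $G_v \leq G_{\ov v}$. Thus $G_v = G_{\ov v}$. By symmetry, the two trees have the same stabilisers of base vertices.

Let $w$ be a surface vertex of $T$. If an element of $G_w$ fixes a base vertex of $\ov T$, then it fixes a base vertex of $T$, and hence an edge at $w$; so it lies in a boundary subgroup. Conversely, each boundary subgroup of $G_w$ fixes a base vertex of $T$, and so one of $\ov T$. It follows from Proposition~\ref{prop:curves} that $G_w$ fixes a vertex $\ov w$ of $\ov T$. This is a surface vertex, since $G_w$ fixes no base vertex of $T$. By symmetry, we get $G_w = G_{\ov w}$ as before.

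Matching vertices with equal stabilisers therefore gives an equivariant bijection that preserves types. In either tree, a base vertex and a surface vertex are an odd distance apart. By $2$-acylindricity, they are adjacent if and only if their stabilisers intersect non-trivially. Hence the bijection is an isomorphism of trees.
\end{proof}

\subsection{Residual finiteness}

The subgroup $\langle a \rangle$ is not closed in the profinite topology of $B$, so the usual criteria for residual finiteness of amalgams do not apply to our groups. We use Dehn filling instead. Peripheral subgroups are listed up to conjugacy.

\begin{thm}[F.~Dahmani {\cite[Theorem~0.1]{dahmani}}] \label{thm:dahmani}
Let $X$ be a finitely generated group, hyperbolic relative to finitely generated subgroups $C,P_1,\ldots,P_r$, where $r \geq 0$ and $C \cong \Z$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Given an embedding of $C$ in a finitely generated group $P$, the amalgam $X *_C P$ is hyperbolic relative to $P,P_1,\ldots,P_r$.
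\item Given an embedding of $C$ in $P_1$, the corresponding HNN-extension of $X$ is hyperbolic relative to $P_1,\ldots,P_r$.
\end{enumerate}
\end{thm}

\begin{thm}[D.~Osin {\cite[Theorem~1.1]{osin}}; see also \cite{gm}] \label{thm:osin}
Let $G$ be hyperbolic relative to $P$, and let $g \in G \setminus \{1\}$. Then there is a finite set $S \subseteq P \setminus \{1\}$ such that $g$ has non-trivial image in $G/\langle\!\langle L \rangle\!\rangle$ whenever $L \unlhd P$ and $L \cap S = \varnothing$.
\end{thm}

\begin{prop} \label{prop:rf}
Let $G$ be obtained by attaching a surface $\Sigma$ to a finitely generated residually finite group $P$. Then $G$ is residually finite.
\end{prop}

\begin{proof}
Let $\gamma_i$ and $h_i$ be as above. The group $\pi_1(\Sigma)$ is hyperbolic relative to $\langle \gamma_1 \rangle,\ldots,\langle \gamma_r \rangle$. Applying the first part of Theorem~\ref{thm:dahmani} once and the second part $r-1$ times, we see that $G$ is hyperbolic relative to $P$.

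Let $g \in G \setminus \{1\}$, and let $S$ be given by Theorem~\ref{thm:osin}. Choose $L \unlhd P$ of finite index, disjoint from $S$, such that each $h_i$ has order $j_i \geq 4$ in $P/L$. Then $\chi(\Sigma) + \sum_i 1/j_i < 0$, so $O = \pi_1(\Sigma)/\langle\!\langle \gamma_1^{j_1},\ldots,\gamma_r^{j_r} \rangle\!\rangle$ is the fundamental group of a closed hyperbolic $2$-orbifold. In particular, $O$ is residually finite and $\gamma_i$ has order $j_i$ in $O$.

Comparing presentations, $G/\langle\!\langle L \rangle\!\rangle$ is the fundamental group of a finite graph of groups with vertex groups $P/L$ and $O$, and with edge groups $\Z/j_i\Z$. Amalgams and HNN-extensions of residually finite groups over finite subgroups are residually finite \cite{baumslag63,bt}. Thus $g$ survives in a residually finite quotient of $G$, and hence in a finite one.
\end{proof}

\subsection{Finite quotients and presentations}

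We compare profinite completions by counting homomorphisms, using the following well-known observation.

\begin{lem} \label{lem:count}
Let $G$ and $\ov G$ be finitely generated groups with $\lvert\Hom(G,Q)\rvert = \lvert\Hom(\ov G,Q)\rvert$ for all finite groups $Q$. Then $G$ and $\ov G$ have isomorphic profinite completions.
\end{lem}

\begin{proof}
Sorting homomorphisms by their images and inducting on $|Q|$, we see that the two groups have equally many surjections onto each $Q$. So they have the same finite quotients, and \cite{dfpr} applies.
\end{proof}

Now let $P$ be a finitely generated group containing $B$. Since $m \in R^\times$, we may define
\[
P[m] = \langle P,x,y \mid [x,y] = a^{1/m} \rangle.
\]
This group is obtained by attaching a one-holed torus to $P$ along $a^{1/m}$.

\begin{prop} \label{prop:profinite}
The groups $P[m]$ and $P[1]$ have isomorphic profinite completions.
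\end{prop}

\begin{proof}
Let $Q$ be a finite group. For $g \in Q$, let $\kappa(g)$ be the number of pairs of elements of $Q$ with commutator $g$. By a formula of Frobenius \cite{frobenius},
\[
\kappa(g) = |Q| \sum_\chi \frac{\chi(g)}{\chi(1)},
\]
where $\chi$ runs over the irreducible complex characters of $Q$. Let $\zeta$ be a primitive $|Q|$-th root of unity, and let $j$ be coprime to $|Q|$. The automorphism $\zeta \mapsto \zeta^j$ of $\Q(\zeta)$ takes $\chi(g)$ to $\chi(g^j)$ and fixes the integer $\kappa(g)$, so $\kappa(g^j) = \kappa(g)$. Every generator of $\langle g \rangle$ has the form $g^j$ for such a $j$. Thus $\kappa(g)$ depends only on $\langle g \rangle$; this observation is classical, see \cite{honda}.

Let $f\colon P \to Q$ be a homomorphism, and let $g = f(a^{1/m})$. As $g$ is conjugate to $g^n$, its order is coprime to $n$, and so to $m$. Hence $g$ and $g^m = f(a)$ generate the same subgroup. Summing over $f \in \Hom(P,Q)$ gives
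\[
\lvert\Hom(P[m],Q)\rvert = \sum_f \kappa(f(a^{1/m})) = \sum_f \kappa(f(a)) = \lvert\Hom(P[1],Q)\rvert,
\]
and we conclude by Lemma~\ref{lem:count}.
\end{proof}

To obtain one-relator groups, we replace the generator $a$ by one of its roots. This device was used by A.~M.~Brunner \cite{brunner} to construct inequivalent one-relator presentations of a single group.

\begin{lem} \label{lem:presentation}
Let $W = W(a,s_1,\ldots,s_r)$ be a word, and let $P = \langle a,s_1,\ldots,s_r \mid WaW^{-1} = a^n \rangle$. Suppose that $a \mapsto a$, $t \mapsto W$ embeds $B$ in $P$. Then
\[
P[m] \cong \langle x,y,s_1,\ldots,s_r \mid wcw^{-1} = c^n \rangle, \quad \text{where } c = [x,y] \text{ and } w = W(c^m,s_1,\ldots,s_r).
\]
\end{lem}

\begin{proof}
The group $P[m]$ is generated by $B$, $x$, $y$ and the $s_i$, subject to the relations $t = W(a,s_1,\ldots,s_r)$ and $a^{1/m} = [x,y]$. By Lemma~\ref{lem:B}\ref{it:B-aut}, $B$ has the presentation $\langle c,t \mid tct^{-1} = c^n \rangle$ on the generators $c = a^{1/m}$ and $t$. The two relations become $t = W(c^m,s_1,\ldots,s_r)$ and $c = [x,y]$, and we use them to eliminate $t$ and $c$.
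\end{proof}

\section{Three-generator groups} \label{sec:three}

In this section we study $G_3(n,m)$ by means of the group
\[
H = \langle a,s \mid (s^{-1}as^2)\,a\,(s^{-1}as^2)^{-1} = a^n \rangle.
\]
Let $\psi\colon H \to \Z$ be given by $\psi(a) = 0$ and $\psi(s) = 1$, let $K = \ker\psi$, and let $a_i = s^ias^{-i}$. The defining relation of $H$ reads $a_{-1}a_1a_{-1}^{-1} = a_0^n$.

\subsection{The splitting}

\begin{lem} \label{lem:H}
The following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \label{it:H-rf} The group $H$ is residually finite.
\item \label{it:H-B} The map $a \mapsto a$, $t \mapsto s^{-1}as^2$ embeds $B$ in $H$, and $G_3(n,m) \cong H[m]$.
\item \label{it:H-elliptic} Every $2$-acylindrical action of $H$ on a tree has a fixed vertex.
\end{enumerate}
\end{lem}

\begin{proof}
Writing $b = a_{-1}$, we have
\[
H = \langle a,b,s \mid sbs^{-1} = a,\ sas^{-1} = b^{-1}a^nb \rangle.
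\]
The elements $a$ and $b^{-1}a^nb$ of the free group $F(a,b)$ do not commute, so they freely generate a subgroup. Thus $H$ is an ascending HNN-extension of $F(a,b)$. Every ascending HNN-extension of a finitely generated free group is residually finite, by a theorem of A.~Borisov and M.~Sapir \cite{borisov-sapir}. This proves \ref{it:H-rf}.

As $\psi(s^{-1}as^2) = 1$, the kernel of $B \to H$ lies in $R$. Each non-trivial subgroup of $R$ meets $\langle a \rangle$ non-trivially, and $a$ has infinite order in $H$, so the kernel is trivial. Lemma~\ref{lem:presentation} now gives \ref{it:H-B}.

For \ref{it:H-elliptic}, Lemma~\ref{lem:elliptic} provides a vertex $v$ fixed by $B$. Then $av = v$ and $as^2v = sv$, so
\[
d(v,s^2v) = d(v,sv) = d(sv,s^2v).
\]
Hence the centre $o$ of the (possibly degenerate) tripod spanned by $v$, $sv$ and $s^2v$ is the midpoint of each of the three geodesics between these vertices. Now $s$ takes $[v,sv]$ to $[sv,s^2v]$, and $a$ takes $[v,s^2v]$ to $[v,sv]$. Therefore both generators of $H$ fix $o$.
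\end{proof}

\subsection{Automorphisms and isomorphisms}

By the Reidemeister--Schreier method,
\begin{equation} \label{eq:K}
K = \langle a_i \ (i \in \Z) \mid a_{i-1}a_{i+1} = a_i^na_{i-1} \text{ for } i \in \Z \rangle.
\end{equation}
The abelianisation of $K$ is therefore the map $\lambda\colon K \to R$ given by $\lambda(a_i) = n^i$. Note that $\lambda(a^r) = r$ for all $r \in R$. Each $\beta \in \Aut(K)$ has a \emph{multiplier} $\mu_\beta \in R^\times$, defined by $\lambda \circ \beta = \mu_\beta\lambda$. The subgroup $K$ is characteristic in $H$, being the preimage of the torsion subgroup of $H/H' \cong \Z \times \Z/(n-1)\Z$.

Automorphisms of $B$ can multiply $R$ by any unit. The next result shows that this freedom is lost in $H$. Its proof uses a Jacobian in the sense of Fox's free differential calculus \cite{fox}.

\begin{prop} \label{prop:multiplier}
If $\alpha \in \Aut(H)$, then the multiplier of $\alpha|_K$ lies in $n^\Z$.
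\end{prop}

\begin{proof}
Let $\F = \Q(\!(z)\!)$ be the field of formal Laurent series. For $g \in K$, set $E(g) = \exp(\lambda(g)z) \in \F^\times$, and write $E_i = E(a_i)$. Call a map $\delta$ from $K$ to an $\F$-vector space a \emph{derivation} if $\delta(gh) = \delta(g) + E(g)\delta(h)$ for all $g,h \in K$. By \eqref{eq:K}, derivations correspond bijectively to sequences $\delta_i = \delta(a_i)$ such that
\begin{equation} \label{eq:recurrence}
E_{i-1}\delta_{i+1} = (E_{i+1}-1)\delta_{i-1} + (1+E_i+\cdots+E_i^{n-1})\delta_i \qquad \text{for all } i \in \Z.
\end{equation}
The coefficients of $\delta_{i+1}$ and $\delta_{i-1}$ are non-zero, so the values $\delta_{-1}$ and $\delta_0$ may be chosen freely and determine $\delta$. We regard elements of $\F^2$ as rows, and let $D\colon K \to \F^2$ be the derivation with $D(a_{-1}) = (1,0)$ and $D(a_0) = (0,1)$.

For $\beta \in \Aut(K)$, let $M_\beta$ be the matrix with rows $D(\beta(a_{-1}))$ and $D(\beta(a_0))$, and let $J_\beta = \det M_\beta$. For all $g \in K$ we have
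\[
D(\beta(g))(z) = D(g)(\mu_\beta z) \cdot M_\beta(z).
\]
Indeed, after substituting $z/\mu_\beta$ for $z$, both sides are derivations in $g$, and they agree at $a_{-1}$ and $a_0$. Given $\gamma \in \Aut(K)$, we apply this to $g = \gamma(a_{-1})$ and $g = \gamma(a_0)$ and take determinants, obtaining the chain rule
\begin{equation} \label{eq:chain}
J_{\beta\gamma}(z) = J_\gamma(\mu_\beta z)J_\beta(z).
\end{equation}
As $J_{\mathrm{id}} = 1$, it follows that $J_\beta \neq 0$ for every $\beta$.

We compute $J_\beta$ in two cases. First, let $\sigma \in \Aut(K)$ be conjugation by $s$, so that $\sigma(a_i) = a_{i+1}$ and $\mu_\sigma = n$. By \eqref{eq:recurrence} with $i = 0$,
\begin{equation} \label{eq:Jsigma}
J_\sigma = -E_{-1}^{-1}(E_1-1) = -nz + O(z^2).
\end{equation}
Second, let $\iota$ be conjugation by an element $h \in K$, so that $\mu_\iota = 1$. We have
\[
D(hgh^{-1}) = E(h)D(g) + (1-E(g))D(h),
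\]
and so $M_\iota = E(h)I + \mathbf{u}D(h)$, where $\mathbf{u}$ is the column $(1-E_{-1},1-E_0)^T$. The derivations $g \mapsto D(g)\mathbf{u}$ and $g \mapsto 1-E(g)$ agree at $a_{-1}$ and $a_0$, and so they are equal. Hence
\[
J_\iota = E(h)\big(E(h)+D(h)\mathbf{u}\big) = E(h).
\]

Now write $\alpha$ for $\alpha|_K$ as well, and let $\mu = \mu_\alpha$. We have $\alpha(s) = hs^\varepsilon$ for some $h \in K$ and $\varepsilon \in \{\pm 1\}$, so that $\alpha\sigma = \iota\sigma^\varepsilon\alpha$ in $\Aut(K)$. Comparing multipliers gives $\varepsilon = 1$. By \eqref{eq:chain} we then have $J_\sigma(\mu z)J_\alpha(z) = J_\alpha(nz)J_\sigma(z)E(h)$, that is,
\[
\frac{J_\sigma(\mu z)}{J_\sigma(z)} = E(h)\,\frac{J_\alpha(nz)}{J_\alpha(z)}.
\]
Both sides are power series. The constant term on the left is $\mu$, by \eqref{eq:Jsigma}. The constant term on the right is $n^j$, where $j \in \Z$ is the least exponent occurring in $J_\alpha$. Thus $\mu = n^j$.
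\end{proof}

\begin{prop} \label{prop:three}
We have $H[m] \cong H[\ov m]$ if and only if $\ov m/m \in n^\Z$.
\end{prop}

\begin{proof}
If $\ov m/m \in n^\Z$, then $a^{1/m}$ and $a^{1/\ov m}$ are conjugate in $B \leq H$, and so the groups are isomorphic.

Conversely, let $\Phi\colon H[m] \to H[\ov m]$ be an isomorphism, and use it to view both Bass--Serre trees as surface trees for $H[m]$. The stabilisers of base vertices are isomorphic to $H$, which is not free as it contains $B$. By Lemma~\ref{lem:H}\ref{it:H-elliptic} and Lemma~\ref{lem:rigid}, the trees are equivariantly isomorphic, with base vertices corresponding to base vertices.

Each tree has one orbit of edges. After composing $\Phi$ with an inner automorphism, we may therefore assume that $\Phi(H) = H$ and $\Phi(a^{1/m}) = a^{\pm 1/\ov m}$. The multiplier of $\Phi|_K$ is then $\pm m/\ov m$, and Proposition~\ref{prop:multiplier} shows that $\ov m/m \in n^\Z$.
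\end{proof}

\section{Four-generator groups} \label{sec:four}

With one more generator, the role of Proposition~\ref{prop:multiplier} can be taken over by a second surface. This gives an invariant that survives in finite index subgroups. Let
\[
Y = \langle a,s,u \mid (u^2sas^{-1})\,a\,(u^2sas^{-1})^{-1} = a^n \rangle.
\]

\begin{lem} \label{lem:Y}
The group $Y$ is obtained by attaching a two-holed projective plane to $B$ along $t$ and $a$. It is residually finite, and $G_4(n,m) \cong Y[m]$.
\end{lem}

\begin{proof}
A two-holed projective plane has Euler characteristic $-1$. Its fundamental group has a free basis $u,b$ such that $u^2b$ and $b$ represent the boundary components. Attaching it to $B$ gives
\[
\langle B,u,b,s \mid u^2b = t,\ b = sas^{-1} \rangle,
\]
and eliminating $b$ and $t$ yields $Y$. In particular, $B$ embeds in $Y$. The remaining claims follow from Proposition~\ref{prop:rf} and Lemma~\ref{lem:presentation}.
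\end{proof}

\begin{prop} \label{prop:four}
If $Y[m]$ and $Y[\ov m]$ are commensurable, then $\ov m/m \in n^\Z$ or $\ov m m \in n^\Z$.
\end{prop}

\begin{proof}
The group $Y[m]$ is obtained by attaching two surfaces to $B$, one along $t$ and $a$, and the other along $a^{1/m}$. Let $T$ be the corresponding surface tree, and let $G \leq Y[m]$ have finite index. Let $\Delta(G,T)$ be the set of ratios
\[
\frac{[G_e : G_e \cap G_f]}{[G_f : G_e \cap G_f]},
\]
where $e$ and $f$ run over the edges that share a base vertex and satisfy $G_e \cap G_f \neq \{1\}$. We claim that
\begin{equation} \label{eq:Delta}
\Delta(G,T) = n^\Z \cup mn^\Z \cup m^{-1}n^\Z.
\end{equation}

We show that each base vertex contributes exactly this set. After replacing $G$ by a conjugate, we may assume that the vertex is the one fixed by $B$. The stabilisers in $Y[m]$ of the edges at this vertex are the $B$-conjugates of $\langle t \rangle$, together with the groups $\langle a^r \rangle$ for $r \in n^\Z \cup m^{-1}n^\Z$. The conjugates of $\langle t \rangle$ are stabilisers in $B$ of points of $\Q$. They therefore meet $R$ trivially, and any two of them are equal or intersect trivially; so they contribute only the ratio $1$. By Lemma~\ref{lem:B}\ref{it:B-index}, we have $G \cap R = jR$ for some $j$ coprime to $n$. Hence $G \cap \langle a^r \rangle = \langle a^{jr} \rangle$ for all $r \in R^\times$. The pair $\langle a^{jr} \rangle$, $\langle a^{jr'} \rangle$ contributes $r'/r$, and \eqref{eq:Delta} follows.

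Suppose now that $G$ is isomorphic to a finite index subgroup of $Y[\ov m]$. This gives a second surface tree $\ov T$ for $G$. In both trees, the stabilisers in $G$ of base vertices are isomorphic to finite index subgroups of $B$, and so are not free. By Lemmas \ref{lem:elliptic} and \ref{lem:rigid}, we have $\Delta(G,T) = \Delta(G,\ov T)$. The result now follows from \eqref{eq:Delta}.
\end{proof}

\section{Two-generator groups} \label{sec:two}

Here we attach a M\"obius band to $B$, in place of a surface of negative Euler characteristic. Write $N = 1+n+\cdots+n^{k-1}$ and $g_q = a^qt^k$, so that
\[
G_2(n,k,q) = B *_{g_q = x^2} \langle x \rangle.
\]
Let $z_q = -q/(n^k-1)$ be the fixed point of $g_q$ in $\Q$.

\subsection{Finite quotients}

\begin{lem} \label{lem:malnormal}
The stabiliser of $z_q$ in $B$ is $\langle g_q \rangle$. Consequently, $\langle g_q \rangle$ is the centraliser of $g_q$ in $B$, and $\langle g_q \rangle \cap h\langle g_q \rangle h^{-1} = \{1\}$ for all $h \in B \setminus \langle g_q \rangle$.
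\end{lem}

\begin{proof}
Suppose that $a^rt^j$ fixes $z_q$. After multiplying by a power of $g_q$, we may assume that $0 \leq j < k$. Then $r = q(1+n+\cdots+n^{j-1})/N$. As $N$ is coprime to $qn$, this lies in $R$ only if $j = 0$, in which case $r = 0$. The other claims hold because $z_q$ is the only fixed point of each non-trivial power of $g_q$.
\end{proof}

\begin{prop} \label{prop:two-finite}
The group $G_2(n,k,q)$ is residually finite, and its profinite completion is isomorphic to that of $G_2(n,k,1)$.
\end{prop}

\begin{proof}
The surjection onto $\Z/2\Z$ that kills $B$ has as its kernel the double $B *_{\langle g_q \rangle} B$, so for the first claim it is enough to consider this double. A non-trivial element of $\langle g_q \rangle$ survives under the retraction onto $B$. Any other non-trivial element is an alternating product of elements $b_1,\ldots,b_r \in B \setminus \langle g_q \rangle$ of the two factors. By Lemma~\ref{lem:malnormal}, there is a finite quotient $Q$ of $B$ in which each $[b_i,g_q]$ is non-trivial. The product is then still reduced in the double of $Q$ along the image of $\langle g_q \rangle$. The latter double is residually finite, and the first claim follows.

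For the second claim, let $Q$ be any finite group. As $\gcd(q,N) = 1$, there is an integer $j \equiv q \pmod N$ that is coprime to $|Q|$. By Lemma~\ref{lem:B}\ref{it:B-aut}, we have $G_2(n,k,q) \cong G_2(n,k,j)$. The $j$-th power map is a permutation of $Q$ that commutes with conjugation and with taking $n$-th powers. Hence replacing the image of $a$ by its $j$-th power, and keeping the images of $t$ and $x$, defines a bijection
\[
\Hom(G_2(n,k,j),Q) \to \Hom(G_2(n,k,1),Q).
\]
We conclude by Lemma~\ref{lem:count}.
\end{proof}

\subsection{Commensurability}

\begin{prop} \label{prop:two-comm}
Let $n = 2$ and let $k$ be an odd prime. If $\ov q \equiv \pm 2^iq \pmod N$ for some $i \geq 0$, then $G_2(2,k,q) \cong G_2(2,k,\ov q)$. Otherwise, these groups are not commensurable.
\end{prop}

\begin{proof}
The first claim follows from Lemma~\ref{lem:B}\ref{it:B-aut}. For the second, let $\Phi\colon G \to \ov G$ be an isomorphism between finite index subgroups of $G_2(2,k,q)$ and $G_2(2,k,\ov q)$.

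In the Bass--Serre trees of the two amalgams, call the cosets of $B$ \emph{base vertices}. The other vertices have valency $2$ and cyclic stabilisers. By Lemma~\ref{lem:malnormal}, no non-trivial element fixes two edges at a base vertex, so both actions are $2$-acylindrical. Using Lemma~\ref{lem:elliptic}, and arguing as in the first paragraph of the proof of Lemma~\ref{lem:rigid}, we see that $\Phi$ matches up the stabilisers of base vertices in $G$ and $\ov G$. After conjugating $\ov G$, we may assume that $\Phi$ maps $P = G \cap B$ onto $\ov G \cap B$. By Lemma~\ref{lem:B}\ref{it:B-affine}, $\Phi|_P$ is conjugation by an affine map $f(z) = \mu z + \nu$.

Let $X$ be the set of non-trivial elements of $P$ that fix a second base vertex. Since the other vertices have valency $2$, these are the non-trivial elements of $P$ lying in a $B$-conjugate of $\langle g_q \rangle$. Their fixed points in $\Q$ therefore form the orbit
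\[
O_q = B \cdot z_q = \bigsqcup_{i=0}^{k-1} \left( -\frac{2^iq}{N} + R \right).
\]
As $\Phi$ takes $X$ to the analogous subset of $\ov G \cap B$, we have $f(O_q) = O_{\ov q}$.

The $k$ cosets making up $O_q$ have sum zero in $\Q/R$. Consequently, if $O_p + \rho = O_{p'}$ for some $\rho \in \Q$ and some integers $p,p'$ coprime to $N$, then $k\rho \in R$. We also have $N\rho \in R$, and $N = 2^k-1 \equiv 1 \pmod k$; hence $\rho \in R$. In particular, the group of translations preserving $O_q$ is exactly $R$, and likewise for $O_{\ov q}$. Thus $\mu R = R$, which means that $\mu \in \pm 2^\Z$. It follows that $O_{\ov q} = O_{\pm q} + \nu$, so $\nu \in R$ and $O_{\ov q} = O_{\pm q}$. Therefore $\ov q \equiv \pm 2^iq \pmod N$ for some $i \geq 0$.
\end{proof}

\subsection{One-relator presentations}

We now show that some of the groups $G_2(n,k,q)$ are one-relator groups, and that not all of them are. Both arguments use the fact that the commutator of the affine maps $z \mapsto \xi z+p$ and $z \mapsto \eta z+r$ is translation by $(\xi-1)r-(\eta-1)p$.

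\begin{lem} \label{lem:two-or}
Let $n = 2$, let $k$ be an odd prime, and suppose that $(2^l-1)q \equiv 1 \pmod N$, where $1 \leq l < k$. Then $G_2(2,k,q)$ has a presentation with two generators and one relator.
\end{lem}

\begin{proof}
Since $\gcd(k,l) = 1$, the free group $F(a,t)$ has a basis $w,y$ in which $t$ has exponent sums $k$ and $l$, respectively. Let $a^pt^k$ and $a^rt^l$ be the images of $w$ and $y$ in $B$. By a theorem of Nielsen \cite[Theorem~3.9]{mks}, $[w,y]$ is conjugate in $F(a,t)$ to $[a,t]^{\pm 1}$. As $[a,t] = a^{-1}$ in $B$, we deduce that $Nr-(2^l-1)p \in \pm 2^\Z$. Multiplying by $q$, we get $p \in \mu q + NR$ for some $\mu \in R^\times$.

By Lemma~\ref{lem:B}\ref{it:B-aut}, an automorphism of $B$ takes $g_q$ to $a^pt^k$. Hence
\[
G_2(2,k,q) \cong \langle a,t,x \mid tat^{-1}a^{-2} = 1,\ x^2 = w \rangle.
\]
Writing $tat^{-1}a^{-2}$ as a word $V(w,y)$ in the new basis and eliminating $w$, we arrive at the presentation $\langle x,y \mid V(x^2,y) = 1 \rangle$.
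\end{proof}

The obstruction in the following example is an ideal class, in the spirit of \cite{fox-smythe} and \cite[Example~5.7]{valiunas}.

\begin{ex} \label{ex:not-or}
The group $G = G_2(9,3,2) = \langle a,t,x \mid tat^{-1} = a^9,\ x^2 = a^2t^3 \rangle$ cannot be generated by two elements, and is not a one-relator group.
\end{ex}

\begin{proof}
Define $\psi\colon G \to \Z$ by $\psi(a) = 0$, $\psi(t) = 2$ and $\psi(x) = 3$. This map is surjective, and its kernel is normally generated by $a$ and $[t,x]$. Let $\omega$ be a primitive cube root of unity, and set
\[
(\Lambda_1,\tau_1,r_1) = (\Z[1/3],-3,-13), \qquad (\Lambda_2,\tau_2,r_2) = (\Z[\omega],-\omega,0).
\]
Then $\Lambda_i = \Z[\tau_i^{\pm 1}]$, $\tau_i^2r_i = 9r_i$ and $\tau_i^3+1 = 2r_i$. We therefore have affine actions $\rho_i$ of $G$ on $\Lambda_i$, given by
\[
\rho_i(a)\colon z \mapsto z+r_i, \qquad \rho_i(t)\colon z \mapsto \tau_i^2z, \qquad \rho_i(x)\colon z \mapsto \tau_i^3z+1.
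\]
The two actions become equal after applying the ring homomorphisms $\Lambda_i \to \Z/13\Z$, where $\omega \mapsto 3$.

The slope of $\rho_i(g)$ is $\tau_i^{\psi(g)}$. Hence $\rho_i(\ker\psi)$ is the group of translations by an ideal $I_i$ of $\Lambda_i$, and any set that normally generates $\ker\psi$ in $G$ gives generators for this ideal. Thus $I_i = (r_i,\tau_i^2-1)$, that is, $I_1 = \Lambda_1$ and $I_2 = (\omega^2-1)\Lambda_2$.

Suppose that $G = \langle g,h \rangle$. After Nielsen moves we may assume that $\psi(g) = 0$ and $\psi(h) = 1$, so that $g$ normally generates $\ker\psi$. Then $\rho_i(g)$ is translation by a generator of $I_i$. The generators of $I_1$ are the numbers $\pm 3^j$, and those of $I_2$ are the numbers $\pm\omega^j(\omega^2-1)$. Reducing modulo $13$, we find that $8$ lies in the subgroup $\{\pm 1,\pm 3,\pm 9\}$ of $(\Z/13\Z)^\times$, which is false.

Finally, $G$ is an amalgam of $B$ and $\Z$ over $\Z$, so it is torsion-free, is not free, and has Euler characteristic $0$. A presentation with $d$ generators and one non-trivial relator that defines a torsion-free group is aspherical \cite{lyndon}, and so the group has Euler characteristic $2-d$. A one-relator presentation of $G$ would therefore have two generators, which we have ruled out.
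\end{proof}

\section{The proofs of Theorem~\ref{thm:main} and its corollaries} \label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas \ref{lem:H} and \ref{lem:Y}, we have $G_3(n,m) \cong H[m]$ and $G_4(n,m) \cong Y[m]$, where $H$ and $Y$ are finitely generated residually finite groups that contain $B$ and do not depend on $m$. Hence $G_3(n,m)$ and $G_4(n,m)$ are residually finite by Proposition~\ref{prop:rf}, and their profinite completions do not depend on $m$ by Proposition~\ref{prop:profinite}. The corresponding claims for $G_2(n,k,q)$ are Proposition~\ref{prop:two-finite}.

Parts \ref{it:main-3} and \ref{it:main-4} are now Propositions \ref{prop:three} and \ref{prop:four}, respectively. Part~\ref{it:main-2} follows from Proposition~\ref{prop:two-comm} and Lemma~\ref{lem:two-or}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:infinite}]
We have $2^\Z \cap 6^\Z = \{1\}$. By Theorem~\ref{thm:main}, the groups $G_3(6,2^i)$ for $i \geq 0$ thus form a family as required for $d = 3$, and the groups $G_4(6,2^i)$ form a pairwise non-commensurable one for $d = 4$. For general $d$, take the free products of the groups $G_3(6,2^i)$ with a free group of rank $d-3$. These are residually finite one-relator groups, and they have isomorphic profinite completions by Lemma~\ref{lem:count}. They are pairwise non-isomorphic by the uniqueness of Grushko decompositions.
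\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:two}]
Let $k$ be an odd prime and let $N = 2^k-1$. For $1 \leq l \leq (k-1)/2$, the number $2^l-1$ has an inverse $q_l$ modulo $N$. By Theorem~\ref{thm:main}, the groups $G_2(2,k,q_l)$ are residually finite two-generator one-relator groups with isomorphic profinite completions.

Write the non-zero residues modulo $N$ as strings of $k$ binary digits. Multiplication by $2$ permutes the digits cyclically, and multiplication by $-1$ exchanges zeros and ones. As $2^l-1$ has exactly $l$ ones, a congruence $q_{l'} \equiv \pm 2^iq_l \pmod N$ forces $l' \in \{l,k-l\}$, and so $l' = l$. Our $(k-1)/2$ groups are therefore pairwise non-commensurable.

The two displayed groups are $G_2(2,5,1)$ and $G_2(2,5,5)$. For the former, eliminate $a = x^2t^{-5}$ and put $y = t$. For the latter, put $y = at^2$, note that $a^5t^5 = y^2t$ in $B$, and eliminate $a = yt^{-2}$ and $t = y^{-2}x^2$. They are not commensurable, since $5 \not\equiv \pm 2^i \pmod{31}$ for all $i$.
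\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:not-or}]
As $2$ is coprime to $1+9+81$, Theorem~\ref{thm:main} shows that $G_2(9,3,1)$ and $G_2(9,3,2)$ are residually finite with isomorphic profinite completions. Eliminating $a = x^2t^{-3}$ gives a one-relator presentation of the first group. The second has none, by Example~\ref{ex:not-or}.
\end{proof}

\end{document}
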